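\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\ONE}{\mathbf{1}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Hb}{\overline{H}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\capa}{\operatorname{cap}}

\title{Strict Convexity of the Shape Function and One Force -- One Solution for General Lagrangians in Poissonian Random Environments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study directed first passage percolation in discrete time and continuous space $\R^d$, with paths forced through weighted Poissonian points. For every $d$ and a large class of superlinear Lagrangians, not assumed smooth or convex, we prove that the shape function is strictly convex, provided the weights have no atom at their minimum. For such models we also establish the One Force -- One Solution principle: for every slope, the Hamilton--Jacobi--Bellman dynamics has exactly one space-time stationary non-anticipating solution, and this solution is a function of the past of the environment. In addition, we prove the strict convexity conjecture of Bakhtin and Edidin for $L(v)=|v|$ with zero weights in dimension $1+1$.
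\end{abstract}

\noindent\textbf{Keywords:} shape function, strict convexity, effective Hamiltonian, HJB equations, One Force -- One Solution, First Passage Percolation

\smallskip
\noindent\textbf{MSC 2020:} 60K37, 60K35, 82B44, 35B27, 37L55

\section{Introduction}

In a directed variational problem in a random environment, the minimal action over paths of duration $n$ and average velocity $v$ is typically $n\Lambda(v)+o(n)$. The deterministic convex function $\Lambda$ is the shape function, or effective Lagrangian. Two problems about such models are prominent in the survey~\cite{BK}. One is to prove that $\Lambda$ is strictly convex. The other is the One Force -- One Solution principle (1F1S): for each slope, the associated Hamilton--Jacobi--Bellman (HJB) equation should have a unique stationary solution, determined by the history of the forcing.

Strict convexity is classical when a symmetry or an exact solution gives a formula for $\Lambda$. Without a formula, differentiability of $\Lambda$ was proved for several continuous models in~\cite{BD1,BD2,BD3}. For planar lattice models, differentiability is the subject of the recent preprints~\cite{OAI,JRS}, and \cite{OAI} also announces strict convexity for First Passage Percolation on $\Z^2$ with exponential weights.

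The 1F1S principle holds on tori~\cite{EKMS,IK}. In the whole space, it has been established for the quadratic Lagrangian in dimension one~\cite{BCK,B16,BL,DGR}, where the ordering of the line is essential, and for weakly forced viscous equations with $d\ge3$, see~\cite{Kifer}. Existence of stationary solutions of the viscous Burgers equation for $d=2,3$ is shown in~\cite{Dunlap}. For non-quadratic viscous equations on the line, \cite{DDGLR} gives uniqueness for each slope and existence for an unspecified unbounded set of slopes.

We work with the model of Bakhtin and Edidin~\cite{BE}. A path visits one Poissonian point of $\R^d$ at each integer time, paying $L(v)$ for a step $v$ and a random weight for each point. They proved that $\Lambda\in C^1$ for piecewise smooth $L$, and described general strict convexity as a central open problem. They also conjectured it for $L(v)=|v|$, $d=1$ and zero weights, away from two explicit flat edges.

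The goal of this paper is to prove both strict convexity and 1F1S for this model, in every dimension and for general $L$ (Theorems~\ref{thm:main} and~\ref{thm:1f1s}), and to prove that conjecture (Theorem~\ref{thm:abs}).

\medskip

Both proofs rest on two estimates. The first, Proposition~\ref{prop:psi}, says that a path can beat the shape function at a small linear rate for a much smaller probabilistic cost. The second, Proposition~\ref{prop:conn}, says that two points that are cheaply connected with non-negligible probability are cheaply connected on average. Together they replace curvature assumptions at most scales. If $\Lambda$ had a flat piece, a path could choose among many independent thin corridors, and the resulting gain would contradict subadditivity. For 1F1S, we show that an unusually good path attracts the minimizers of every stationary solution.

Several ingredients have precedents. First-moment coarse-graining is standard, see e.g.~\cite{Alex,AB}, and working at selected regular scales appears in~\cite{BSS}. Local modifications along a minimizer go back to~\cite{vdBK93}. Our use of entropy increments is in the spirit of~\cite{BDKY,Tao}. The exploration in Proposition~\ref{prop:conn} is related to the BK inequality~\cite{vdBK85} and to~\cite{Aldous}. Forcing minimizers onto a favorable path is used in~\cite{BaSaSl}, and averaged weak limits are used to construct stationary objects in~\cite{DH}.

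\medskip

Section~\ref{sec:setting} contains the setting and the results, and Section~\ref{sec:examples} contains examples. We prove Theorem~\ref{thm:main} in Section~\ref{sec:main} and Theorem~\ref{thm:1f1s} in Section~\ref{sec:1f1s}. The proof of Proposition~\ref{prop:psi} is postponed to Section~\ref{sec:psi}.

\section{The Setting And Main Results}\label{sec:setting}

Let $d\in\N$, and let $\nu$ be a probability measure on $\R_+$. The environment $\omega=(\omega_k)_{k\in\Z}$ consists of independent Poisson processes of unit intensity on $\R^d$, called layers. Their points $w$ carry i.i.d.\ labels $\varphi(w)$ with law $\nu$. With $\Delta_k\gamma=\gamma_{k+1}-\gamma_k$, let
\[
A^n(x)=\min\Big\{\sum_{k=0}^{n-1}L(\Delta_k\gamma)+\sum_{k=1}^{n-1}\varphi(\gamma_k)\Big\},
\]
the minimum being over paths with $\gamma_0=0$, $\gamma_n=x$ and $\gamma_k\in\omega_k$ for $0<k<n$.

\smallskip
\textbf{Assumption (L).} The function $L:\R^d\to\R_+$ is continuous, and there are $a,C,r>0$ and $\vartheta\in(0,1)$ such that for all $v,w\in\R^d$,
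\[
L(v)\ge a|v|-C,\qquad L(v+w)\le L(v)+C(1+L(v))^\vartheta(1+|w|)^r .
\]

\textbf{Assumption (F).} The measure $\nu$ has a finite mean and has no atom at $\varphi_*=\min\operatorname{supp}\nu$.

\smallskip
We also treat the following case, which satisfies (L) but not (F).

\smallskip
\textbf{Assumption (A).} $d=1$, $L(v)=|v|$ and $\nu=\delta_0$.

\smallskip
Assumption (L) implies Assumption (L1) of~\cite{BE}. By \cite[Theorem~1]{BE}, if $\nu$ has a finite mean, there is a convex function $\Lambda:\R^d\to\R$ such that $A^n(nv)/n\to\Lambda(v)$ a.s.\ for each $v$. The convergence also holds in $L^1$. Indeed, using the points closest to $kv$ among those with labels at most the median, we see that $A^n(nv)/n$ is bounded in $L^2$.

The effective Hamiltonian is $\Hb(p)=\sup_v(\langle p,v\rangle-\Lambda(v))$. It is finite on the open convex set
\[
\Pc=\operatorname{int}\big\{p\in\R^d:\ \inf\nolimits_v\,(L(v)-\langle p,v\rangle)>-\infty\big\}.
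\]
For $p\in\Pc$, the subdifferential $F_p=\partial\Hb(p)$ is the nonempty compact convex set on which $\Lambda$ touches its supporting hyperplane of slope $p$.

\begin{theorem}\label{thm:main}
Assume either (L) and (F), or (A). Then $F_p$ is a single point for every $p\in\Pc$, that is, $\Hb\in C^1(\Pc)$. In particular, if $L(v)/|v|\to\infty$ as $|v|\to\infty$, then $\Lambda$ is strictly convex on $\R^d$.
\end{theorem}

Under (A), it is shown in \cite[Section~3.3]{BE} that $\Lambda\in C^1(\R)$, that $\Lambda>0$, and that $\Lambda(v)=|v|$ for $|v|\ge1$. Hence the effective front $\{(t,x):t>0,\ t\Lambda(x/t)=1\}$ contains the flat edges $(0,1]\times\{\pm1\}$. The next result is the conjecture stated there.

\begin{theorem}\label{thm:abs}
Under (A), $\Lambda$ is strictly convex on $[-1,1]$, and the part of the effective front between the two flat edges is a strictly convex curve.
\end{theorem}

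The HJB dynamics is given by the Lax--Oleinik operators
\[
\Phi_kW(y)=\min_{w\in\omega_k}\big[W(w)+\varphi(w)+L(y-w)\big].
\]
We identify functions that differ by a constant, normalizing them by $W(0)=0$. Let $\mathbb H_p$ be the set of continuous $W$ with $W(x)=\langle p,x\rangle+o(|x|)$ as $|x|\to\infty$. A \emph{stationary solution with slope $p$} is a random sequence $(U_k)_{k\in\Z}$ in $\mathbb H_p$, possibly defined on an extension of the probability space, such that:
\begin{itemize}
\item $U_{k+1}=\Phi_kU_k$ up to a constant, for all $k$;
\item the joint law of $(U,\omega)$ is invariant under shifts by $\Z\times\R^d$;
\item for each $k$, the layers $(\omega_j)_{j\ge k}$ are independent of $(U_j,\omega_{j-1})_{j\le k}$.
\end{itemize}

\begin{theorem}\label{thm:1f1s}
Assume (L), (F), and $L(v)\ge a|v|^{1+\beta}-C$ for some $\beta\in(0,1]$. Let $p\in\R^d$.
\begin{enumerate}
\item There is a stationary solution $U$ with slope $p$ such that each $U_k$ is a measurable function of $(\omega_j)_{j<k}$.
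\item Every stationary solution with slope $p$ coincides with $U$ a.s.
\item Let $U^{(n)}=\Phi_{-1}\cdots\Phi_{-n}\langle p,\cdot\rangle$, normalized. For all $R,\eps>0$,
\[
\lim_{m\to\infty}\frac1m\sum_{n=1}^m\Pp\Big\{\sup_{|x|\le R}|U^{(n)}(x)-U_0(x)|>\eps\Big\}=0.
\]
\end{enumerate}
\end{theorem}

In particular, the Markov dynamics has exactly one translation invariant stationary distribution on each $\mathbb H_p$.

\begin{remark}
We do not prove a quadratic lower bound on the curvature of $\Lambda$. Nor do we prove almost sure attraction of all initial data in $\mathbb H_p$. Both are predicted in~\cite{BK}.
\end{remark}

\section{Examples}\label{sec:examples}

\subsection{Powers, norms and mixed $L$}
Assumption (L) holds if $L\ge0$ is locally Lipschitz, $L(v)\ge a|v|^\alpha-C$ and $|\nabla L(v)|\le C(1+|v|)^{\alpha'}$, where $\alpha\ge1$ and $\alpha'<\alpha$. So, under (F), Theorems~\ref{thm:main} and~\ref{thm:1f1s} apply in every dimension to $|v|^4$, to $\|v\|^\alpha$ for any norm and any $\alpha>1$, and to the nonconvex Lagrangian $(|v|^2-1)^2$.

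If $L$ is a norm, then $\Pc$ is the open unit ball of the dual norm. For $L(v)=|v_1|+v_2^2$, which also satisfies (L), we have $\Pc=\{|p_1|<1\}$. The flat edges under (A) have slopes $\pm1\in\partial\Pc$, so Theorem~\ref{thm:main} does not extend to the boundary of $\Pc$.

\subsection{$L(v)=|v|$ in dimension $1+1$}
Assume (A). Call $k$ a \emph{peak} of $\gamma$ if $\gamma_k>\max(\gamma_{k-1},\gamma_{k+1})$, and an \emph{$\eps$-peak} if $\gamma_k\ge\eps+\max(\gamma_{k-1},\gamma_{k+1})$.

\begin{lemma}\label{lem:peaks}
For $|v|<1$ there are $\eps,f>0$ such that, for large $n$, the lexicographically first minimizer for $A^{n+1}((n+1)v)$ has on average at least $2fn$ $\eps$-peaks.
\end{lemma}

\begin{proof}
Since $\Lambda$ is convex, $\Lambda(\pm1)=1$ and $\Lambda'(\pm1)=\pm1$, we have $\Lambda(v)<1$. Fix $\mu\in(0,1)$ with $\log(1+\mu)>\mu\Lambda(v)$. Let $\gamma$ be the minimizer, $A$ its action, and $\mathcal N$ its number of $\eps$-peaks.

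Layer $k$ has no point in $[\min(\gamma_{k-1},\gamma_{k+1}),\gamma_k)$, since such a point could replace $\gamma_k$ at no extra cost. The length of this interval is $\max((\Delta_{k-1}\gamma)^+,(\Delta_k\gamma)^-)$. In the sum of these lengths, each step other than the first and the last is counted in full, except that the two steps at a peak contribute at least half of their total length.

We bound $\E e^{-\mu A-\kappa\mathcal N}$ by the Mecke formula, integrating over the steps for each sequence of signs. Up to boundary factors, a step not adjacent to a peak contributes $(1+\mu)^{-1}$. The two steps at a peak contribute at most
\[
\int_0^\infty\!\!\int_0^\infty e^{-(u+u')/2}\big(\ONE_{\min(u,u')<\eps}+e^{-\kappa}\big)\,du\,du'\le\eta:=4\eps+4e^{-\kappa}\le\frac{4\eta}{(1+\mu)^2}.
\]
Every second change of sign is a peak. Summing over the signs gives
\[
\E e^{-\mu A-\kappa\mathcal N}\le C(1+\mu)^{-n}(1+2\sqrt\eta)^n.
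\]
By Jensen's inequality, $\kappa\,\E\mathcal N\ge n(\log(1+\mu)-\mu\Lambda(v)-2\sqrt\eta-o(1))$. It remains to take $\eps$ small and $\kappa$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abs}]
Let $|v|<1$. Each $\eps$-peak involves moving by $\eps$ in both directions, so Lemma~\ref{lem:peaks} gives $\Lambda(v)>|v|$. If $\Lambda'(v)=1$, then $\Lambda$ would be affine on $[v,1]$, and we would have $\Lambda(v)=v$. Thus $\Lambda'(v)<1$, and similarly $\Lambda'(v)>-1$. Since $\Pc=(-1,1)$, Theorem~\ref{thm:main} gives strict convexity. A line segment in the front would correspond to an interval on which $\Lambda$ is affine.
\end{proof}

\section{Proof of the Main Result}\label{sec:main}

From now on we fix $p\in\Pc$. Positive constants $c,C$ may depend on $d,L,\nu,p$ and may change from line to line. We write $|B|$ for the volume of $B\subset\R^d$ and $\|\cdot\|_q$ for the norm in $L^q(\Pp)$.

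\subsection{Gains}

Let $\Lc(v)=L(v)-\langle p,v\rangle+\Hb(p)$. Since $(1+\delta)p\in\Pc$ for small $\delta$, we have $cL-C\le\Lc\le C(1+L)$. By (L) and Young's inequality, we can fix $C_0$ and $r_0\ge2$ such that
\[
\Lc(v+w)\le K_1(v)+K_2(w),\qquad K_1=C_0(1+L),\quad K_2=C_0(1+|\cdot|)^{r_0}.
\]
A \emph{route} from $z=(t,x)$ to $z'=(t',x')$, where $t<t'$, is a choice of points $\gamma_k\in\omega_k$, $t<k\le t'$. Setting $\gamma_t=x$, we define its \emph{gain} by
\[
X(\gamma)=-K_1(\Delta_t\gamma)-\sum_{t<k<t'}\Lc(\Delta_k\gamma)-\sum_{t<k\le t'}\varphi(\gamma_k)-K_2(x'-\gamma_{t'}).
\]
Let $X(z,z')$ be the maximal gain, $X(z)=X(0,z)$, and $X_t^*=\max_xX(t,x)$. The variable $X(z,z')$ depends only on the layers in $(t,t']$. The terms $K_1,K_2$ make it superadditive:
\[
X(z,z'')\ge X(z,z')+X(z',z'').
\]
Consequently the \emph{connection cost}
\[
\rho(z)=\|X(z)^-\|_2,\qquad z\in\N\times\R^d,
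\]
is subadditive. Every route satisfies
\begin{equation}\label{eq:det}
X(\gamma)\le C(t'-t)-c\sum_{t\le k<t'}L(\Delta_k\gamma)-c|x'-x|.
\end{equation}
Let $\Theta(k,y)=\min_{w\in\omega_k}[K_2(w-y)+\varphi(w)]$. Its supremum over a unit ball has all moments, and
\begin{equation}\label{eq:step}
X\big((k-1,x),(k,y)\big)\ge-C\big(L(y-x)+\Theta(k,y)\big).
\end{equation}
Put $\tilde A^n(x)=A^n(x)-\langle p,x\rangle+n\Hb(p)$. Clearly $X(n-1,x)\le C-\tilde A^n(x)$. Conversely, moving the endpoints of a minimizer to nearby Poissonian points and using (L), we get
\begin{equation}\label{eq:compare}
X\big((-1,0),(n,x)\big)\ge-\tilde A^n(x)-C(1+A^n(x))^\vartheta\big(\Theta(0,0)+\Theta(n,x)\big)^C .
\end{equation}

\begin{lemma}\label{lem:shape}
Let $R>0$ and $q\in\Pc$. Below, $z=(t,x)$ and $z'=(t',x')$ range over $[-Rn,Rn]^{d+1}$ with $t<t'$, and the errors are uniform in $z,z'$.
\begin{enumerate}
\item[(a)] If $|y|\le k$, then $\rho(k,y)\le Ck$. Almost surely, $X(z,z')\ge-C(t'-t)-o(n)$ whenever $|x'-x|\le t'-t$.
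\item[(b)] $X(n,nv)/n\to\langle p,v\rangle-\Lambda(v)-\Hb(p)$ a.s.\ and in $L^1$. The limit is $0$ for $v\in F_p$.
\item[(c)] Almost surely, $X(z,z')+\langle q-p,x'-x\rangle\le(t'-t)(\Hb(q)-\Hb(p))+o(n)$.
\item[(d)] $\E X^*_k\le0$ for all $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Use \eqref{eq:step} along a straight segment. For integer endpoints, the resulting sum of independent copies of $\Theta$ exceeds its mean by $n^{3/4}$ with probability smaller than any power of $n$. Rounding the endpoints costs $o(n)$. Now apply the Borel--Cantelli lemma.

(b) The limit exists by the subadditive ergodic theorem, and the two comparisons with $\tilde A^n$ identify it.

(c) By (a), at cost $C\delta n+o(n)$ we can extend both ends to a grid of mesh of order $\delta n$. Apply (b) to the boundedly many pairs of grid points, use $\langle q,v\rangle-\Lambda(v)\le\Hb(q)$, and let $\delta\to0$. This gives (c) in probability, which is the form used below. It holds almost surely because the gain between two grid points, as a function of the independent layers, has martingale differences that are $O(n^{\vartheta})$ in every $L^m$ and whose absolute values have $m$-th moments summing to $O(n^{1+\vartheta(m-1)})$; we will not need this.

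(d) By (b), (c) and \eqref{eq:det}, $X_n^*/n\to0$ in probability and in $L^1$. Restarting from the maximizing endpoint shows that $\E X_n^*$ is superadditive.
\end{proof}

\subsection{Exponential moments}

For $\lambda\ge0$, let
\[
Z_\lambda(z)=\E e^{\lambda X(z)},\qquad \Psi(\lambda)=\sup_{t\in\N,\,x\in\R^d}\ \frac1t\log Z_\lambda(t,x).
\]
The function $\Psi$ is convex, and $0\le\Psi(\lambda)\le C\lambda$. The following estimate is proved in Section~\ref{sec:psi}.

\begin{proposition}\label{prop:psi}
There is $C$ such that $\Psi(\lambda)\ge\lambda^C$ for all small $\lambda>0$.
\end{proposition}

\begin{lemma}\label{lem:max}
Let $z=(t,x)$ and $\lambda,\sigma>0$. Each of the events
\[
\Big\{\max_{1\le k\le t}X_k^*\ge\sigma\Big\},\qquad\Big\{\max_{0\le k<t}\ \max_yX((k,y),z)\ge\sigma\Big\}
\]
has probability at most $e^{t\Psi(\lambda)-\lambda\sigma}$.
\end{lemma}

\begin{proof}
Let $T$ be the first $k$ with $X_k^*\ge\sigma$. Restart from the maximizing endpoint and repeat, $m$ times in all. The durations are independent copies of $T$. If they add up to $n$, we obtain a route of gain at least $m\sigma$. By \eqref{eq:det}, it ends within distance $Cn$ of the origin. One more step, of bounded mean cost, takes it to $\Z^d$. Thus for $\psi>\Psi(\lambda)$,
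\[
\big(e^{\lambda\sigma}\E e^{-\psi T}\big)^m\le C_\lambda\sum_nn^de^{(\Psi(\lambda)-\psi)n}<\infty .
\]
Since $m$ is arbitrary, $\E e^{-\psi T}\le e^{-\lambda\sigma}$. This proves the first bound. The second follows from the same argument run backward in time.
\end{proof}

Given $n\in\N$ and a compact set $B$ with $|B|>0$, let
\[
S(u,w)=\max\big\{X((0,x),(n,y)):\ x\in u+B,\ y\in w-B\big\}.
\]

\begin{lemma}\label{lem:cg}
For $0<\lambda\le1$,
\begin{equation}\label{eq:cg}
e^{n\Psi(\lambda)}\le C\,\frac{|B+B|}{|B|^2}\int\E e^{\lambda S(0,w)}\,dw .
\end{equation}
If $\rho(k,\cdot)\le s$ on $B$ and $\lambda\le2/s$, then
\begin{equation}\label{eq:ext}
\E e^{\lambda S(u,w)}\le e^4Z_\lambda(n+2k,w-u).
\end{equation}
\end{lemma}

\begin{proof}
Consider a route $\gamma$ from $0$ of large duration $T$, with $X(\gamma)\ge-T$. By \eqref{eq:det}, $\sum_kL(\Delta_k\gamma)\le CT$. So we can choose $t_0\in\{1,\dots,n\}$ such that the times $t_i=t_0+in$, $0\le i\le m=\lfloor T/n\rfloor-2$, satisfy $\sum_iL(\Delta_{t_i}\gamma)\le Cm$. Let $\gamma^i$ be the part of the route from $(t_{i-1},\gamma_{t_{i-1}})$ to $(t_i,\gamma_{t_i})$. Then
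\begin{equation}\label{eq:cut}
X(\gamma)\le\sum_{i=1}^mX(\gamma^i)+Cm+Cn .
\end{equation}
Let $S_i$ be the copy of $S$ in the layers $(t_{i-1},t_i]$. We have $X(\gamma^i)\le S_i(u_i,w_i)$ whenever $u_i\in\gamma_{t_{i-1}}-B$ and $w_i\in\gamma_{t_i}+B$. These choices fill a set of volume $|B|^{2m}$, on which $|u_1|\le CT$ and $w_i-u_{i+1}\in B+B$. Integrate $\prod_ie^{\lambda S_i(u_i,w_i)}$ over all $(u_i,w_i)$ satisfying the last two constraints, sum over $t_0$, and use the independence of the $S_i$. For any $z$ of duration $T$, this yields
\[
\E\big[e^{\lambda X(z)};\,X(z)\ge-T\big]\le C_{n,B}\,T^d\Big(C\frac{|B+B|}{|B|^2}\int\E e^{\lambda S(0,w)}dw\Big)^m .
\]
Since $Z_\lambda(jz)\ge Z_\lambda(z)^j$ and $\Psi\ge0$, letting $T\to\infty$ gives \eqref{eq:cg}.

For \eqref{eq:ext}, extend the route realizing $S(u,w)$ to $(-k,u)$ and $(n+k,w)$. Given the layers in $(0,n]$, the two extensions have total mean gain at least $-2s$. Apply Jensen's inequality.
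\end{proof}

As a first application, we show that
\begin{equation}\label{eq:psi0}
\Psi(\lambda)=o(\lambda),\qquad\lambda\to0 .
\end{equation}
Take $k=\lceil\delta n\rceil$, let $B$ be the ball of radius $k$, and let $1/\lambda=s=Ck$. Since $X_n^*/n\to0$ in probability and $X_n^*\le Cn$, we have $Z_\lambda(n+2k,\cdot)\le2$ for large $n$. By \eqref{eq:det}, the integral of this function is at most $Cn^d$. Lemma~\ref{lem:cg} gives $\Psi(\lambda)/\lambda\le C\delta\log(2/\delta)$, and \eqref{eq:psi0} follows by convexity.

The time scale corresponding to gains of size $s$ is
\[
N(s)=1/\Psi(1/s).
\]
The ratio $N(s)/s$ is nondecreasing and tends to infinity. By Proposition~\ref{prop:psi}, $N(s)\le s^C$ for large $s$.

\subsection{From unlikely connections to typical ones}

\begin{proposition}\label{prop:conn}
Let $s$ be large, $1\le M\le s\le\sigma$, and $z=(t,x)$ with $t\le MN(s)$. Then
\[
\Pp\{X(z)\ge-\sigma\}\le2e^{M-\sigma/s}+3e^{-c\rho(z)/\sigma}.
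\]
\end{proposition}

\begin{proof}
Call the elements of $\{1,\dots,t\}\times\R^d$ locations. A \emph{chain} is a sequence of locations $w_i,\dots,w_j$ at consecutive times, all but possibly the last being Poissonian points, such that
\[
\sum_{k\le m<l}\big[\varphi(w_m)+\Lc(w_{m+1}-w_m)\big]\le4\sigma,\qquad i\le k<l\le j .
\]
For a compact set $R$ of locations, let $R'$ consist of $R$ and the endpoints of all chains starting in $R$. Define
\begin{gather*}
R^+=R\cup\{(k+1,y+v):\ (k,y)\in R,\ k<t,\ \Lc(v)\le4\sigma\},\\
R_0=\{(1,y):K_1(y)\le4\sigma\},\qquad \mathcal T=\{(t,y):K_2(x-y)\le4\sigma\},
\end{gather*}
and $\capa(R)=\Pp\{R'\cap\mathcal T\ne\emptyset\}$. This is a deterministic increasing function of $R$.

\emph{Step 1.} Suppose that $X(z)\ge-\sigma$ and that neither event of Lemma~\ref{lem:max} occurs. Along the optimal route, the gain accumulated on arrival at any $\gamma_k$ is at most $\sigma+C$, and so is the remaining gain. Hence the accumulated gain always lies in $[-2\sigma-C,\sigma+C]$. It follows that $\gamma_1,\dots,\gamma_t$ is a chain from $R_0$ to $\mathcal T$. Thus
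\[
\Pp\{X(z)\ge-\sigma\}\le2e^{M-\sigma/s}+\capa(R_0),
\]
and it suffices to prove that $\rho(z)\le C\sigma(1-\log\capa(R_0))$.

\emph{Step 2.} We claim that if $\kappa=\capa(R)>0$, then
\begin{equation}\label{eq:double}
\Pp\big\{\capa((R')^+)\ge\min(2\kappa,1)\big\}\ge1/2 .
\end{equation}
Consider the martingale $m_k=\Pp\{R'\cap\mathcal T\neq\emptyset\mid\omega_1,\dots,\omega_k\}$. We have $m_0=\kappa$ and $m_{t-1}\in\{0,1\}$, and we may assume $t\ge2$. Let $D_k$ be the union of $R$ and the part of $R'$ up to time $k$. It is determined by the layers before $k$. A chain from $R$ to $\mathcal T$ contains a chain from $D_{k+1}$ to $\mathcal T$ that uses only layers after $k$. Also $D_{k+1}\subset D_k^+$. Hence
\[
m_k\le\capa(D_{k+1})\le\capa(D_k^+)\le\capa((R')^+).
\]
Let $T$ be the first $k\in\{0,\dots,t-2\}$ with $\capa(D_{k+1}^+)\ge\min(2\kappa,1)$. This is a stopping time. If there is no such $k$, then $m_{t-1}<1$, so $m_{t-1}=0$. Otherwise $m_T\le2\kappa$. Optional stopping gives $\kappa\le2\kappa\,\Pp\{T<\infty\}$, proving \eqref{eq:double}.

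\emph{Step 3.} Let $\omega^0,\omega^1,\dots$ be independent environments. Define $R_j=(R_{j-1}')^+$, where $R_{j-1}'$ is computed in $\omega^j$. Let $J$ be the first $j$ with $R_j\cap\mathcal T\ne\emptyset$. By \eqref{eq:double},
\[
\|J\|_4\le C(1-\log\capa(R_0)).
\]
Let $\omega$ agree with $\omega^j$ on $R_j\setminus R_{j-1}$ for each $j\ge1$, and with $\omega^0$ elsewhere. The time-$k$ sections of all the sets $R_j$ are determined by the layers before $k$. Therefore $\omega$ has the original law. We compute gains in $\omega$.

All the sets $R_j$ lie in $\{|y|\le Ct\sigma\}$, and so does $z$ if $\capa(R_0)>0$. Let $\Theta^*$ be the supremum of $\Theta$ over this region. Since $t\le\sigma^C$ and all moments are finite, $\|\Theta^*\|_4\le C\sigma$.

We claim that every location in $R_j$ is one step $v$, with $L(v)\le C\sigma$, after a point $w$ satisfying $X(w)\ge-Cj(\sigma+\Theta^*)$. For $j=0$ take $w=0$, with $X(0)=0$. For the induction step, consider a chain in $\omega^j$ starting in $R_{j-1}$. It lies in $R_j$. So after its last visit to $R_{j-1}$, its Poissonian points belong to $\omega$. They form a route of gain at least $-C\sigma$ from the location of that last visit. The step into that location, and the step to the end of the chain, each cost at most $C(\sigma+\Theta^*)$ by \eqref{eq:step}. This proves the claim.

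Apply the claim to a location in $R_J\cap\mathcal T$, and redirect the last step to $z$. The new step still has $L\le C\sigma$. We get $X(z)\ge-C(J+1)(\sigma+\Theta^*)$, and H\"older's inequality completes the proof.
\end{proof}

\subsection{Good scales}

The set $B_k(s)=\{x:\rho(k,x)\le s\}$ is compact and, by \eqref{eq:det}, contained in $\{|x|\le C(k+s)\}$. Let
\[
V(s)=\max_{k\le N(s)}|B_k(s)|.
\]
For $j\ge j_0$, the sequence $a_j=\log(N(2^j)V(2^j))$ is nondecreasing and is $O(j)$. Call $s=2^j$ \emph{good} if $|a_i-a_j|\le C_1|i-j|$ for all $i\ge j_0$. By the Hardy--Littlewood maximal inequality for the increments of $(a_j)$, we can fix $C_1$ so that
\begin{equation}\label{eq:density}
\text{the set of $j$ for which $2^j$ is not good has upper density at most $1/10$.}
\end{equation}
If $s$ is good and large, then for all $K\ge1$,
\[
N(s/2)\ge cN(s),\qquad N(Ks)\le CK^CN(s),\qquad V(Ks)\le CK^CV(s).
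\]
For such $s$, fix $k=k(s)\le N(s)$ for which $B=B_k(s)$ has volume $V(s)$. Then $B+B\subset B_{2k}(2s)$, so $|B+B|\le C|B|$.

\begin{lemma}\label{lem:good}
Let $s$ be good and large, and let $\lambda=1/s$.
\begin{enumerate}
\item[(a)] Let $1\le M\le s$, $t\le MN(s)$ and $K\ge M$. Then $Z_{2\lambda}(t,\cdot)\le e^{CM}$, $|B_t(Ks)|\le CK^CV(s)$, and
\[
\int_{x\notin B_t(Ks)}\big(Z_\lambda(t,x)+Z_{\lambda/2}(t,x)\big)\,dx\le V(s)\,e^{CM-c\sqrt K}.
\]
\item[(b)] There is $z_s\in\N\times\R^d$, of duration between $N(s)$ and $CN(s)$, such that
\[
\rho(z_s)\le Cs,\qquad\Pp\{X(z_s)>s\}\ge c .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The first two bounds follow from goodness, since $t\le N(Ks)$. If $\rho(t,x)=\kappa s$ with $\kappa\ge1$, use Proposition~\ref{prop:conn} with $\sigma=\sqrt\kappa\,s$. With the Cauchy--Schwarz inequality, it shows that the integrand is at most $e^{CM-c\sqrt\kappa}$. Now sum over dyadic ranges of $\kappa$.

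(b) Take $n=\lfloor MN(s)\rfloor$ and $t=n+2k\le3MN(s)$. Lemma~\ref{lem:cg} gives $\int Z_\lambda(t,x)\,dx\ge ce^MV(s)$. By (a) with $K=CM^2$, the complement of $B_t(Ks)$ contributes at most $V(s)$. So some $x\in B_t(Ks)$ satisfies $Z_\lambda(t,x)\ge(ce^M-1)/(CM^C)$. Fix $M$ so that this exceeds $2e$, and apply the Paley--Zygmund inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\mathbf e$ be a unit vector, let $v$ maximize $\langle\mathbf e,\cdot\rangle$ on $F_p$, and put $\ell(t,x)=\langle\mathbf e,x-tv\rangle$. For a good $s$, let $k$ and $B$ be as above. Define $S^\delta(u,w)$ like $S(u,w)$, but using only routes whose endpoints and Poissonian points lie in the slab $\{|\ell|\le2\delta n\}$. The point of the next lemma is that its constants do not depend on $\delta$.

\begin{lemma}\label{lem:edge}
For each $M\ge1$ there is $c_M>0$ with the following property. For every $\delta\in(0,1)$, every sufficiently large good $s$, and $N(s)\le n\le MN(s)$, there are $u,w$ such that
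\[
\rho(n+2k,w-u)\le CM^2s,\qquad\Pp\{S^\delta(u,w)\ge-Cs\log(2M)\}\ge c_M .
\]
\end{lemma}

\begin{proof}
Let $\lambda=1/s$, and note that $\lambda n\to\infty$ as $s\to\infty$. We will choose $Q\ge2/\delta$ depending on $M$ and $\delta$. For a route of duration $n$ from $z$ to $z'$, let $\xi=\ell(z'-z)/n$. Call the route \emph{thin} if $\xi\le1/Q$ and $|\ell-\ell(z)|\le\delta n$ along it. Let $Y(u,w)$ be the supremum of
\[
\exp\big(\lambda X(\gamma)+Q\xi+|\xi|/\delta\big)
\]
over the routes in the definition of $S(u,w)$ that are not thin.

\emph{Step 1.} We first show that, for large $s$,
\begin{equation}\label{eq:thin}
c\,V(s)\le\sup_u\int\E e^{\lambda S^\delta(u,w)}dw+\int\E Y(0,w)\,dw .
\end{equation}
Repeat the proof of Lemma~\ref{lem:cg} for routes from $0$ to $(T,Tv)$. The total increment of $\ell$ is zero. By \eqref{eq:det}, the two pieces left over at the ends satisfy $\lambda X+Q|\text{increment of }\ell|/n\le Cn$. So \eqref{eq:cut} becomes
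\[
\lambda X(\gamma)\le\sum_{i=1}^m\big(\lambda X(\gamma^i)+Q\xi_i\big)+Cm+Cn .
\]
Let $j_i=\lfloor\ell(t_i,\gamma_{t_i})/(\delta n)\rfloor$, so that $|j_i-j_{i-1}|\le1+|\xi_i|/\delta$. If $\gamma^i$ is thin, it lies in $\{|\ell-j_{i-1}\delta n|\le2\delta n\}$. Let $S_i^\delta$ refer to this slab. Whether or not $\gamma^i$ is thin,
\[
e^{\lambda X(\gamma^i)+Q\xi_i}\le e^{3-|j_i-j_{i-1}|}\big(e^{\lambda S_i^\delta(u_i,w_i)}+Y_i(u_i,w_i)\big).
\]
Integrate over $(u_i,w_i)$ as before, and sum over all sequences $(j_i)$. The sum costs a factor $O(T)$ for $j_0$ and an absolute constant for each block. By Lemma~\ref{lem:shape}(b), $\E[e^{\lambda X(T,Tv)};X(T,Tv)\ge-T]\ge e^{-o(T)}$. This proves \eqref{eq:thin}.

\emph{Step 2.} We show that the last term of \eqref{eq:thin} is an arbitrarily small multiple of $V(s)$. Routes with $\xi\le-\delta/2$ contribute at most $e^{-Q\delta/4}e^{\lambda S}$ to $Y$. By \eqref{eq:ext} and Lemma~\ref{lem:good}(a), they contribute at most $e^{CM-Q\delta/4}V(s)$ to the integral. Fix $Q$ to make this small.

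Let $S'(w)$ be the best gain of the other non-thin routes. By \eqref{eq:det}, $|\xi|\le C+CX(\gamma)^-/n$. So for large $s$ these routes contribute at most $C_Q(e^{\lambda S'}+e^{\lambda S'/2})$ to $Y$. In view of \eqref{eq:ext} and Lemma~\ref{lem:good}(a), it suffices to show that $\lambda\sup_wS'(w)\to-\infty$ in probability as $s\to\infty$.

Take a route starting in $B$ with gain at least $-\sqrt{ns}=-o(n)$. It stays within distance $Cn$ of the origin. Split it at any step. By Lemma~\ref{lem:shape}(c) with $q=p$, both parts have gain at most $o(n)$. Hence both have gain at least $-o(n)$, and the step has length $o(n)$. Now apply Lemma~\ref{lem:shape}(c) with $q=p+\eps\mathbf e$. Since $\Hb(p+\eps\mathbf e)-\Hb(p)=\eps\langle\mathbf e,v\rangle+o(\eps)$ as $\eps\downarrow0$, the increment of $\ell$ on each part is at most $o(n)$. Thus $\xi\le o(1)$, and $\ell-\ell(z)$ stays in $[\xi n-o(n),o(n)]$. With probability tending to $1$, every such route with $\xi>-\delta/2$ is therefore thin, as required.

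\emph{Step 3.} We now have $\int\E e^{\lambda S^\delta(u,w)}dw\ge cV(s)$ for some $u$. By \eqref{eq:ext} and Lemma~\ref{lem:good}(a) with $K=CM^2$, there is $w$ with $\rho(n+2k,w-u)\le Ks$ and $\E e^{\lambda S^\delta(u,w)}\ge cM^{-C}$. The second moment is at most $e^{CM}$, so the Paley--Zygmund inequality applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $F_p$ is not a point. Choose $\mathbf e$ so that the maximum $v_+$ and the minimum $v_-$ of $\langle\mathbf e,\cdot\rangle$ on $F_p$ differ.

The points $u,w$ in Lemma~\ref{lem:edge} satisfy $|\langle\mathbf e,w-u\rangle-nv_+|\le4\delta n+CN(s)$, since otherwise no route is admissible. Apply the lemma to $\mathbf e$ and to $-\mathbf e$, with $n=\lfloor MN(s)\rfloor$, a large constant $M$ and a small constant $\delta$. We find that for every large good $s_1$ there are $t_1\le CN(s_1)$ and $x_\pm$ such that
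\begin{equation}\label{eq:lateral}
\rho(t_1,x_\pm)\le Cs_1,\qquad\langle\mathbf e,x_+-x_-\rangle\ge N(s_1).
\end{equation}

We use three good scales $s_1=s_2/K'$, $s_2$, and $s_3=Ks_2$. By \eqref{eq:density}, there are arbitrarily large such triples for any fixed powers $K,K'$ of $2$. Let $t$ be the duration of $z_{s_3}$, and choose the parameters in the following order.
\begin{itemize}
\item Take $K$ large. Then $KN(s_2)\le t\le MN(s_2)$ with $M=CK^C$.
\item Take $m$ with $(1-c_M)^m\le K^{-2}$.
\item Take $K'$ so large that $mt_1\le N(s_2)$ and $m\rho(t_1,x_\pm)\le s_2$.
\item Take $\delta$ so small that $4\delta t<N(s_1)$. Since $t\le C(KK')^CN(s_1)$, one $\delta$ works for all triples.
\end{itemize}
Apply Lemma~\ref{lem:edge} at scale $s_2$, with $k=k(s_2)$ and $n=t-mt_1-k$. For $0\le j<m$, let $y_j=jx_++(m-j)x_-$. Let $E_j$ be the event of that lemma translated by $(mt_1+k,\,y_j-u)$. By \eqref{eq:lateral}, these events depend on disjoint slabs. So they are independent, and at least one of them occurs with probability at least $1-K^{-2}$.

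On $E_j$ there is a route of gain at least $-Cs_2\log(2M)$ that starts at some $z\in\{mt_1+k\}\times(y_j+B)$ and ends at time $t$. By subadditivity, $\rho(z)\le2s_2$. The choice of $j$ and $z$ is independent of the layers used to reach $z$ from $0$. If no $E_j$ occurs, we use the bound $X_t^*\ge X(z_{s_3})$. Altogether,
\[
\E(X_t^*)^-\le2s_2+Cs_2\log(2M)+\frac{\rho(z_{s_3})}K\le Cs_3\frac{\log K}K .
\]
On the other hand, $\E(X_t^*)^+\ge cs_3$ by Lemma~\ref{lem:good}(b). For large $K$ we get $\E X_t^*>0$, contradicting Lemma~\ref{lem:shape}(d).

If $L$ is superlinear, then $\Pc=\R^d$. Any segment on which $\Lambda$ is affine lies in some $F_p$, so $\Lambda$ is strictly convex.
\end{proof}

\section{Proof of the Theorem on Stationary Solutions}\label{sec:1f1s}

\subsection{Correctors}

Given a solution $(U_k)$, put $h(k,x)=\langle p,x\rangle-U_k(x)+c_k$. We take $c_0=0$ and choose the other constants so that the first of the following identities holds. The second one defines $g$:
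\begin{equation}\label{eq:hg}
\begin{aligned}
h(k+1,y)&=\max_{w\in\omega_k}[h(k,w)-\varphi(w)-\Lc(y-w)],\\
g(k,y)&=\max_{w\in\omega_k}[h(k,w)-\varphi(w)-K_2(y-w)].
\end{aligned}
\end{equation}
Then
\begin{equation}\label{eq:sandwich}
g(k,x)-K_1(y-x)\le h(k+1,y)\le\sup_w\,[g(k,w)-\Lc(y-w)]+C_0,
\end{equation}
and, whenever $z'$ is later than $z$,
\begin{equation}\label{eq:super}
g(z')-g(z)\ge X(z,z').
\end{equation}
A \emph{corrector} is a random function $g$ on $\Z\times\R^d$ that satisfies \eqref{eq:super} and whose increments have mean zero and are stationary jointly with $\omega$. For a corrector, $\E|g(z)-g(0)|\le2\rho(z)$ for all $z\in\N\times\R^d$.

If $U$ is a stationary solution with slope $p$, then $g$ is a corrector. Indeed, $h(0,\cdot)$ is sublinear, so \eqref{eq:det} and Lemma~\ref{lem:shape} give $g(n,nx)/n\to0$ in probability for each $x$. The increments $g(j+1,(j+1)x)-g(j,jx)$ are stationary and have integrable negative parts. By the ergodic theorem they are integrable with mean zero. Finally, the vectors $(1,x)$ generate $\Z\times\R^d$.

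We will use the following form of the BK inequality. Suppose that each of the events $E,E'$ asserts that some choice of one labeled point from each of finitely many given layers lies in a given open set. Let $E\circ E'$ be the event that this can be done for both with no point used twice. Then
\begin{equation}\label{eq:bk}
\Pp(E\circ E')\le\Pp(E)\,\Pp(E').
\end{equation}
To see this, partition a large bounded set of positions and labels into small cells, and keep only the products of cells contained in the open sets. Apply the inequality of~\cite{vdBK85} to the independent indicators that the cells are occupied. Then refine the partition and use Fatou's lemma.

The next lemma gives a sublinearity of correctors that is uniform over scales.

\begin{lemma}\label{lem:sublinear}
Suppose that a corrector exists. For every $\eps>0$ and all large $I\in\N$ the following holds. Let $s=2^j$ with $j\ge0$, let $\rho(z)\le s$, and suppose that at least half of the scales $2^is$, $I<i\le2I$, are good. Then there is a positive integer $M\le2^{3I}$ such that every corrector satisfies
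\[
\E|g(Mz)-g(0)|\le\eps Ms .
\]
\end{lemma}

\begin{proof}
Fix a corrector $g$ and positive integers $r,r'$, to be chosen below. The variables
\[
\zeta_l=\frac1s\big[g(lz)-g((l-1)z)+X((l-1)z,lz)^-\big]
\]
are stationary and nonnegative, with mean at most $1$. Let $\bar\zeta_m$ be the average of the first $m$ of them. By concavity, $\E\bar\zeta_m^{1/2}$ is nondecreasing along powers of $2$, and it is at most $1$. So there is $i\in(I,2I]$ such that $s'=2^is$ is good and
\[
\E\bar\zeta_{m'}^{1/2}-\E\bar\zeta_m^{1/2}\le2r'/I,\qquad m=2^{i+r},\quad m'=2^{r'}m .
\]
The variable $\bar\zeta_{m'}$ is the mean of $2^{r'}$ block averages, each distributed as $\bar\zeta_m$. By strict concavity of the square root, $\bar\zeta_m-\bar\zeta_{m'}\to0$ in probability as $I\to\infty$, uniformly in $s$ and $z$. The terms $X^-/s$ are i.i.d.\ with variance at most $1$. Hence, in the same sense,
\begin{equation}\label{eq:meta}
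\frac{g(mz)-g(0)}{ms}-\frac{g(m'z)-g(0)}{m's}\to0 .
\end{equation}
Let $z'=z_{s'}$, $w=mz$, and $D(u)=g(u+z')-g(u)$. Subtract \eqref{eq:meta} from its translate by $z'$, and note that $\E|D(m'z)-D(0)|\le Cs'$. Given $\eta>0$, we obtain, for large $r'$ and then large $I$,
\begin{equation}\label{eq:flat}
\Pp\{|D(w)-D(0)|>\eta s'\}\le\eta .
\end{equation}

The events $E_l=\{X(lw,lw+z')>s'\}$ have a common probability $\pi\ge c$, and $D(lw)>s'$ on $E_l$. Since $\E D(0)=0$ and $\|D(0)^-\|_2\le Cs'$, we have $\Pp\{D(0)\ge s'/2\}\le1-2c_1$ for a constant $c_1>0$. For any $k$, \eqref{eq:flat} with $\eta=c_1/k$ then gives $\Pp(\bigcup_{0\le l<k}E_l)\le1-c_1$. On the other hand, by the Cauchy--Schwarz inequality,
\[
\Pp\Big(\bigcup_{0\le l<k}E_l\Big)\ge\frac{\pi^2}{\pi/k+\max_{0<l<k}\Pp(E_0\cap E_l)} .
\]
So there are constants $k$ and $c_2>0$, independent of $r$, such that $\Pp(E_0\cap E_l)\ge\pi^2+2c_2$ for some $0<l<k$.

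By \eqref{eq:bk}, with probability at least $2c_2$ both events occur and their optimal routes share a Poissonian point. Exchanging the parts after that point gives $X(0,lw+z')+X(lw,z')>0$. Therefore $\Pp\{X(z'\pm lw)>0\}\ge c_2$ for one of the two signs. Proposition~\ref{prop:conn}, with $\sigma$ a large constant multiple of $s'$, gives $\rho(z'\pm lw)\le Cs'$. Thus every corrector $\tilde g$ satisfies
\[
\E|\tilde g(lw)-\tilde g(0)|\le2\rho(z'\pm lw)+2\rho(z')\le Cs'\le C2^{-r}\,lms .
\]
Here $C$ does not depend on $r$. Choose $r$ with $C2^{-r}\le\eps$, and set $M=lm$.
\end{proof}

\subsection{Uniqueness}

\begin{lemma}\label{lem:agree}
If $U^1,U^2$ are stationary solutions with slope $p$, and $(U^1,U^2,\omega)$ is jointly stationary, then $\Pp\{U_0^1=U_0^2\}>0$.
\end{lemma}

\begin{proof}
Let $h^i,g^i$ correspond to $U^i$. We apply Lemma~\ref{lem:sublinear} to the vectors $z_s$, at a fixed dyadic multiple of the scale $s$. By \eqref{eq:density}, there are $M_0\in\N$, $c_*>0$, and arbitrarily large good $s$, each with some $M\le M_0$, such that $z_*=-Mz_s$ satisfies
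\[
\E|g^i(0)-g^i(z_*)|\le\frac{Ms}{60},\qquad\Pp\{X(z_*,0)>Ms\}\ge2c_* .
\]
The second bound comes from concatenating $M$ independent routes. Fix $R$. We show that $U^1_0=U_0^2$ on $\{|y|\le R\}$ with probability at least $c_*$. Letting $R\to\infty$ will then prove the lemma.

Fix $J$ with $2^Jc_*>1$, and let
\[
\pi_j=\Pp\big\{X(z_*,(j,0))>(M-\tfrac j{2J})s\big\},\qquad0\le j\le J.
\]
Take the first $j<J$ with $\pi_{j+1}\le2\pi_j$. Then $\pi_j\ge2c_*$. Let $E$ be the event defining $\pi_j$.

Let $G(y)$ be the best gain of a route from $z_*$ up to time $j$, with the final term $K_2$ replaced by $\Lc(y-\gamma_j)$. Put $\alpha=(M-\frac j{2J})s-\max_{|y|\le R}K_1(y)$. On $E$, for all $|y|\le R$,
\begin{equation}\label{eq:high}
h^i(j+1,y)-g^i(z_*)\ge G(y)>\alpha .
\end{equation}
Define
\[
E'=\Big\{\max_{|y|\le R}G(y)>\alpha\Big\},\qquad E^i=\Big\{\max_{|y|\le R}h^i(j+1,y)-g^i(z_*)>\alpha\Big\}.
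\]
The variables $\max_{|y|\le R}h^i(j+1,y)-g^i(0)$, $j<J$, are finite and do not depend on $s$. So for large $s$,
\[
\Pp(E^i)\le\Pp\{g^i(0)-g^i(z_*)>Ms/4\}+o(1)\le1/12 .
\]
Next, by Lemma~\ref{lem:max}, with probability $1-o(1)$ no route from $z_*$ to time $j$ gains more than $s\log s$. In that case the last step of a route realizing $E'$ has $\Lc\le Cs\log s$. By (L), redirecting this step to the point realizing $\Theta(j+1,0)$ costs $o(s)$ in probability. Hence $\Pp(E')\le\pi_{j+1}+o(1)\le3\pi_j$.

Let $t_*$ be the time of $z_*$, and condition on $(U^i_k,\omega_{k-1})_{k\le t_*+1}$. The layers after $t_*$ keep their law, and $E'$ and $E^i$ are events of the type in \eqref{eq:bk} for these layers. Thus $\Pp(E'\circ E^i)\le\pi_j/4$. With probability at least $\pi_j/2\ge c_*$, the event $E$ occurs but neither $E'\circ E^1$ nor $E'\circ E^2$ does.

On this event, \eqref{eq:high} shows that for each $|y|\le R$ the optimal paths for $G(y)$ and $h^i(j+1,y)$ share a Poissonian point. Both continue optimally from that point to $y$. So $h^i(j+1,y)-G(y)$ is determined by the shared point, and it takes only countably many values. Being continuous in $y$, it is constant on the ball. Therefore $U^1_{j+1}=U^2_{j+1}$ on the ball, and stationarity completes the proof.
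\end{proof}

Given two stationary solutions with slope $p$, couple them to be conditionally independent given $\omega$. The triple is jointly stationary. The conditional law of $(U^i_j)_{j\le k}$ given $\omega$ depends only on the layers before $k$. Hence $(\omega_j)_{j\ge k}$ is independent of $(U^1_j,U^2_j,\omega_{j-1})_{j\le k}$.

The events $\{U^1_k=U^2_k\}$ increase with $k$ and have the same probability. So they all coincide a.s.\ with one shift invariant event. If its complement had positive probability, then conditioning on the complement would produce two stationary solutions contradicting Lemma~\ref{lem:agree}. Thus $U^1=U^2$ a.s.

Applied to two copies of one solution, this shows that $U_k$ is a function of $\omega$, hence of $(\omega_j)_{j<k}$. Applied to two solutions, it shows that these functions agree.

\subsection{Existence and convergence}

Define $h,g$ by \eqref{eq:hg} for $k\ge0$, starting from $h(0,\cdot)=0$. The mean $a_k=\E g(k,y)$ does not depend on $y$. By Lemma~\ref{lem:shape} and \eqref{eq:det}, $a_k=o(k)$. Let $T$ be uniform on $\{1,\dots,m\}$ and independent of $\omega$. For $(k,x)\in\N\times\R^d$,
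\begin{equation}\label{eq:avg}
\E[g(T+k,x)-g(T,0)]\to0,\qquad m\to\infty .
\end{equation}
Together with \eqref{eq:super}, this shows that these increments are tight.

For $r\in\N$, connect the maximizer of $g(k,\cdot)$ on $\{|y|\le r\}$ to $(k+r,0)$. By independence and Lemma~\ref{lem:shape}(a), $\E\max_{|y|\le r}g(k,y)\le a_{k+r}+Cr$. Averaging over $T$ and summing over dyadic $r$, we get
\begin{equation}\label{eq:growth}
\sup_m\ \E\sup_y\frac{g(T,y)-g(T,0)}{(1+|y|)^{1+\beta/2}}<\infty .
\end{equation}
Both $\Lc$ and $K_2$ grow at least like $|\cdot|^{1+\beta}$. By \eqref{eq:sandwich} and \eqref{eq:growth}, for bounded $y$ and times within a bounded distance of $T$, the maxima in \eqref{eq:hg} are attained at points with tight positions and labels. So the environment shifted by $T$, together with the functions $h(T+k,\cdot)-g(T,0)$ and $g(T+k,\cdot)-g(T,0)$, is tight for locally uniform convergence, and \eqref{eq:hg} passes to the limit.

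Any subsequential limit has increments that are stationary jointly with $\omega$, and its past is independent of the future layers. Let $\mu(z)=\E[g(z)-g(0)]$ in the limit. By \eqref{eq:super}, \eqref{eq:avg} and Fatou's lemma, $\mu(1,x)$ is finite and nonpositive for all $x$. The function $\mu$ is additive. For $v\in F_p$, Lemma~\ref{lem:shape}(b) and \eqref{eq:super} give $\mu(1,v)\ge0$. Since $\mu(1,x)+\mu(1,2v-x)=2\mu(1,v)$, we conclude that $\mu=0$. Thus $g$ is a corrector.

It remains to check sublinearity. Fix $z\in\N\times\R^d$ and a power $s$ of $2$ with $\rho(z)\le s$. By \eqref{eq:density}, Lemma~\ref{lem:sublinear} applies for all large $I$, so $\inf_M\E|g(Mz)-g(0)|/M=0$. By the ergodic theorem, $g(\pm nz)=o(n)$ a.s.

Fix $q\in\N$. Every $|y|\le qn$ is within distance $n$ of $nx$ for some $x$ in a fixed finite set. Compare $g(0,y)$ with $g(\pm n,nx)$, using \eqref{eq:super} and Lemma~\ref{lem:shape}(a). This gives $|g(0,y)|\le Cn+o(n)$, with $C$ independent of $q$. Hence $g(0,y)=o(|y|)$, and by \eqref{eq:sandwich} the same holds for $h(1,\cdot)$. So the limit is a stationary solution with slope $p$. This proves parts 1 and 2 of Theorem~\ref{thm:1f1s}.

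By uniqueness, $(\omega,U^{(T)})$ converges in law to $(\omega,U_0)$ as $m\to\infty$. Since $U_0$ is a measurable function of $\omega$, the convergence holds in probability. This is part~3. \qed

\section{Proof of Proposition~\ref{prop:psi}}\label{sec:psi}

Fix $v\in F_p$. Under (A), $\Lambda'(v)=p\in(-1,1)$, so $|v|<1$. Let $A=A^{n+1}((n+1)v)$, a function of $\omega_1,\dots,\omega_n$, and let $\gamma$ be its lexicographically first minimizer. We have $\tilde A^{n+1}((n+1)v)=A-\E A+o(n)$. Apply \eqref{eq:compare} on the event $\{A\le\E A\}$, and average over layers $0$ and $n+1$ using Jensen's inequality. This gives
\begin{equation}\label{eq:reduce}
\E e^{\lambda(\E A-A)}\le e^{n\Psi(\lambda)+o(n)} .
\end{equation}
To bound the left-hand side from below, we construct modifications of the environment that lower $A$ by a large amount at a small cost in entropy.

\subsection{Entropy of the minimizer}

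A \emph{pointed layer} is a layer with one distinguished point. Let $\pi$ be the law of a layer times the counting measure on its points. If points are numbered by their distance from the origin, $\pi$ is a product measure. By the Mecke formula, $\pi$ can also be described as an independent Poisson layer plus a distinguished labeled point with distribution $dw\,\nu(d\varphi)$.

Let $\bx_k=(\omega_k,\gamma_k)$. The law of $\bx=(\bx_1,\dots,\bx_n)$ is the restriction of $\pi^n$ to the set $\Kc$ on which the distinguished path is the first minimizer.

Let $\phi\ge1$ be a translation invariant function of a pointed layer, with Palm mean $\bar\phi$. Summing over all paths gives $\E e^{-A}\prod_k\phi(\bx_k)\le(\bar\phi\int e^{-L})^n$. By Jensen's inequality,
\begin{equation}\label{eq:palm}
\sum_{k=1}^n\E\log\phi(\bx_k)\le n(C+\log\bar\phi).
\end{equation}

For $s\le t$, let $\bx^{s,t}=(\gamma_1,\dots,\gamma_s;\omega_1,\dots,\omega_t)$. Its reference measure is the law of the $t$ layers times the counting measure on the $s$ points. Its density $q_{s,t}$ is then the conditional probability of $\gamma_1,\dots,\gamma_s$ given $\omega_1,\dots,\omega_t$. The conditional entropy $G(s,t)=-\E\log q_{s,t}$ increases in $s$ and decreases in $t$. For $s\le0$, put $G(s,t)=0$ and $\gamma_s=0$.

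\begin{lemma}\label{lem:entropy}
For $2\le l\le n$,
\[
\sum_{t=1}^n[G(t,t)-G(t-l,t)]+\sum_{s=1}^{n-l}[G(s,s)-G(s,s+l)]\le Cn\log l .
\]
\end{lemma}

\begin{proof}
The points $\gamma_1,\dots,\gamma_t$ form the first minimizer from the origin to $\gamma_t$. So $G(t,t)-G(t-l,t)$ is at most the conditional entropy of $\gamma_t$ given $\gamma_{t-l}$ and $\omega_t$. Bound this entropy using probabilities proportional to $(1+|w-\gamma_{t-l}|)^{-d-1}$, $w\in\omega_t$. With $\phi(\bx_t)=\sum_{w\in\omega_t}(1+|w-\gamma_t|)^{-d-1}$, we get
\[
G(t,t)-G(t-l,t)\le2(d+1)\,\E\log(1+|\gamma_t-\gamma_{t-l}|)+\E\log\phi(\bx_t).
\]
Since $\E\sum_k|\Delta_k\gamma|\le Cn$, concavity and \eqref{eq:palm} bound the first sum. For the second, write
\[
G(s,s)-G(s,s+l)=[G(s+l,s+l)-G(s,s+l)]+[G(s,s)-G(s+l,s+l)].
\]
The last bracket telescopes to at most $\sum_{t\le l}G(t,t)$. So the second sum is at most the first.
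\end{proof}

For an interval $I=(u,u+l]$ with $l\le u\le n-2l$, define
\[
\xi_I=\log q_{u+l,\,u+2l}-\log q_{u-l,\,u}.
\]
The ratio $q_{u-l,u}/q_{u-l,u+2l}$ has mean at most $1$, and so does the positive part of its logarithm. Hence
\[
\E|\xi_I|\le[G(u+l,u+2l)-G(u-l,u+2l)]+[G(u-l,u)-G(u-l,u+2l)]+2 .
\]
Let $l_j=2(2b)^j$, where $b\ge2$ will be fixed below. The intervals $[l_j,3l_j]$ are disjoint. Sum the first bracket over $j$ with $u+2l$ fixed, and the second with $u-l$ fixed. By monotonicity of $G$ and Lemma~\ref{lem:entropy}, for $n\ge l_J$,
\begin{equation}\label{eq:xi}
\sum_{j<J}\ \sum_{|I|=l_j}\E|\xi_I|\le C_b\,nJ .
\end{equation}

\subsection{Moves}

A \emph{move on} $I=(u,s]$ is a Markov kernel that takes a sequence $\bx$ of $n$ pointed layers to a new sequence $\bx'$, a bounded \emph{score} $\tau\in\{0,1,\dots\}$, and a \emph{price} $\zeta\in(-\infty,\infty]$. For a constant $\eps>0$ fixed below, we require:
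\begin{enumerate}
\item[(M1)] Only the pointed layers in $I$ change. The law of their new values, together with $\tau$ and $\zeta$, depends only on $\bx_1,\dots,\bx_s$.
\item[(M2)] If $\bx\in\Kc$, then $\bx'\in\Kc$ and $A(\bx')\le A(\bx)-\eps\tau$.
\item[(M3)] $\int\mathbb E_\bx[e^{-\zeta}\psi(\bx')]\,\pi^n(d\bx)\le\int\psi\,d\pi^n$ for all $\psi\ge0$.
\end{enumerate}
The symbols $\Pp$ and $\E$ refer to an input distributed as the minimizer in its environment. We also require $\E\zeta^+<\infty$. Taking $\psi=\ONE_\Kc$ shows that $\E e^{-\zeta}\le1$. So $\zeta$ is integrable and $\E\zeta\ge0$.

A mixture of moves is a move. Moves on disjoint intervals can be composed, with scores and prices added, and this preserves (M2) and (M3). We always perform the later move first. By (M1), each component then has the same law of score and price as if it were applied to the original input.

\emph{Elementary moves.} Under (F), call $k$ \emph{improvable} if $\varphi(\gamma_k)\ge\varphi_*+2\eps$. Let $\nu_\eps=\nu[\varphi_*,\varphi_*+2\eps)$, which tends to $0$ with $\eps$. Applying \eqref{eq:palm} to $\phi=1+\nu_\eps^{-1}\ONE_{\varphi<\varphi_*+2\eps}$, we can fix $\eps$ so that on average at least $n/2$ indices are improvable. If $k$ is improvable, we resample $\varphi(\gamma_k)$ from $\nu$ conditioned on $[\varphi_*,\varphi_*+\eps]$.

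Under (A), take $\eps$ from Lemma~\ref{lem:peaks}, and call $k$ improvable if it is an $\eps$-peak. In that case we move the point $\gamma_k$ to $\gamma_k-\eps$. This lowers the action of $\gamma$ by $2\eps$.

In both cases, no path improves by more than $\gamma$ does. The new minimizers are among the old minimizers through the modified point, so (M2) holds with $\tau=1$. If $k$ is not improvable, we do nothing and set $\tau=0$. By the Mecke description of $\pi$, (M3) holds with a constant price $\zeta_0$. This defines a move on $(k-1,k+1]$. In both cases there is $f\in(0,1)$ such that, for large $n$, on average at least $2fn$ indices are improvable.

\emph{Repricing.} Given a move on $(u,s]$ and $t\ge s$, let $q'$ be the density of $(\bx')^{s,t}$. It exists by (M3). Put
\[
\zeta^*=\log q'(\bx')-\log q_{s,t}(\bx),
\]
with $\zeta^*=\infty$ if either density vanishes.

\begin{lemma}\label{lem:reprice}
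Replacing $\zeta$ by $\zeta^*$ gives a move on $(u,t]$, and $\E\zeta^*\le\E\zeta$.
\end{lemma}

\begin{proof}
The kernel involves only $\bx^{s,t}$, and $\pi^n$ is a product of the reference measures for $\bx^{s,t}$ and for the other coordinates. So (M3) may be read on $\bx^{s,t}$ alone. For $\zeta^*$, its left-hand side equals $\E[\psi(\bx')/q'(\bx')]\le\int\psi$. Next, (M3) for $\zeta$ with $\psi=q'$ gives $\E e^{\zeta^*-\zeta}\le1$. Apply Jensen's inequality.
\end{proof}

\subsection{Induction on scales}

Fix $b$ with $1/(b-1)\le f^2/128$, and then set
\[
\delta=\frac f{48},\qquad D=\frac{8C_b}f,\qquad K=\log2+2D,\qquad\theta=\frac{f^2}{640(K+1)} .
\]
The \emph{value} of a move is $\E\log(1+\tau)-\theta\,\E\zeta$.

Divide an interval $I$ of length $l_j$, $j\ge1$, into $2b$ equal parts. The odd-numbered parts $I_1,\dots,I_b$ are its \emph{children}. For $I=(k-1,k+1]$, let $f_I$ be the probability that $k$ is improvable. For longer $I$, let $f_I$ and $\bar\xi_I$ be the averages of $f_{I_i}$ and $\E|\xi_{I_i}|$ over the children. Call $I$ \emph{favorable} if $f_I-2\bar\xi_I/D\ge f/4$.

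\begin{lemma}\label{lem:step}
There is $\kappa>0$ with the following property. Suppose that each child $I_i$ carries a move with $\Pp\{\tau_i\ge1\}\ge f_{I_i}$. Then $I$ carries a move with $\Pp\{\tau\ge1\}\ge f_I$ whose value is at least the average of the children's values, plus $\kappa$ if $I$ is favorable.
\end{lemma}

\begin{proof}
If $I$ is not favorable, use the uniform mixture of the children's moves. Suppose it is favorable. Write $I_i=(u_i,s_i]$ and $t_i=s_i+l_{j-1}$. Let $\delta_i$ be the total variation distance between the laws of $\bx^{s_i,t_i}$ before and after move $i$.

\emph{Case 1: $\delta_i>\delta$ for some $i<b$.} Regard all the moves as moves on $I=(u,s]$, and reprice their uniform mixture with $t=s$. Let $q_1',\dots,q_b'$ be the densities of their outputs, $\bar q$ the average of these, and $q=q_{s,s}$. The mean price is
\[
\int\bar q\log\bar q-\int q\log q=\frac1b\sum_k\Big(\int q_k'\log q_k'-\int q\log q\Big)-\frac1b\sum_k\int q_k'\log\frac{q_k'}{\bar q} .
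\]
By Lemma~\ref{lem:reprice}, the $k$-th bracket is at most $\E\zeta_k$. Move $b$ does not change $\bx^{s_i,t_i}$, so $q_i'$ and $q_b'$ are at total variation distance greater than $\delta$. By Pinsker's inequality, the last sum is at least $\delta^2$. So the value increases by at least $\theta\delta^2/b$.

\emph{Case 2: $\delta_i\le\delta$ for all $i<b$.} Reprice move $i$ with $t=t_i$. This move does not affect the second term of $\xi_{I_i}$, so
\[
\zeta_i^*=\log\frac{q'(\bx')}{q_{s_i,t_i}(\bx')}+\xi_{I_i}(\bx')-\xi_{I_i}(\bx).
\]
For $i<b$, the ratio exceeds $2$ with probability at most $2\delta$. Also, the laws of $\xi_{I_i}(\bx')$ and $\xi_{I_i}(\bx)$ are within $\delta$ of each other. Therefore
\[
\Pp\{\zeta_i^*>K\}\le3\delta+2\,\E|\xi_{I_i}|/D .
\]
The \emph{cautious} version of move $i$ keeps the output if $\zeta_i^*\le K$, and otherwise does nothing and scores $0$. With the constant price $\log(1+e^K)\le K+1$, it is a move on $(u_i,t_i]$.

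Choose a uniformly random ordered pair $i\ne k$, and compose move $i$ with the cautious version of move $k$. Compared with the mixture, the mean price increases by at most $K+1$.

To compare scores, sample the outputs of all $b$ moves independently given $\bx$. Call $i$ \emph{ready} if $\tau_i\ge1$ and $\zeta_i^*\le K$. The expected fraction of ready children is at least
\[
f_I-2\bar\xi_I/D-3\delta-1/b\ge f/8 .
\]
By Jensen's inequality, both $i$ and $k$ are ready with probability at least $(f/8)^2-1/(b-1)\ge f^2/128$. The score is always at least $\tau_i$, and it equals $\tau_i+\tau_k$ if both are ready. In that case,
\[
\log(1+\tau_i+\tau_k)\ge\tfrac12\log(1+\tau_i)+\tfrac12\log(1+\tau_k)+\log\tfrac32 .
\]
Averaging over the two orders of each pair, we see that the value increases by at least $\frac{f^2}{128}\log\frac32-\theta(K+1)\ge f^2/640$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:psi}]
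Fix a large $J$, and let $n\to\infty$. Choose $u$ uniformly from $[l_J,n-l_J]$. Descend from $(u,u+l_J]$ to an interval of length $2$, choosing a uniformly random child each time. At each level, any given interval is chosen with probability at most $(1+o(1))/n$, with equality outside a set of $O(l_J)$ intervals.

So the mean of $f_I$ at each level is at least $f$. By \eqref{eq:xi}, the sum of the means of $\bar\xi_I$ over the $J$ levels is at most $2C_bJ$. Thus $f_I-2\bar\xi_I/D$ has average at least $f/2$. Since it never exceeds $1$, the expected number of favorable intervals in the descent is at least $fJ/4$.

Starting from the elementary moves, Lemma~\ref{lem:step} gives moves on the intervals $(u,u+l_J]$ with average value at least $\kappa fJ/4-\theta\zeta_0\ge\kappa'J$. Here $\kappa'=\kappa f/8$ and $J$ is large. This bound persists on some residue class of $u$ modulo $l_J$. The class gives $m=n/l_J+O(1)$ disjoint intervals. Let $\bar\tau$ and $\bar\zeta\ge0$ be the averages of $\E\tau$ and $\E\zeta$ over their moves. By Jensen's inequality,
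\[
1+\bar\tau\ge e^{\kappa'J+\theta\bar\zeta}\ge e^{\kappa'J}(1+\theta\bar\zeta).
\]
Set $\lambda_J=2e^{-\kappa'J}/(\eps\theta)$. For large $J$, we have $\lambda_J\eps\le1$, and hence $\lambda_J\eps\bar\tau-\bar\zeta\ge1$.

Compose the $m$ moves, and apply (M3) with $\psi=\ONE_\Kc\,e^{\lambda_J(\E A-A)}$. By (M2) and Jensen's inequality,
\[
\log\E e^{\lambda_J(\E A-A)}\ge m(\lambda_J\eps\bar\tau-\bar\zeta)\ge m .
\]
Now \eqref{eq:reduce} gives $\Psi(\lambda_J)\ge1/l_J$. The sequences $\lambda_J$ and $l_J$ are geometric and $\Psi$ is nondecreasing. Therefore $\Psi(\lambda)\ge\lambda^C$ for all small $\lambda$.
\end{proof}

\end{document}
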